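# The six-wave kinetic equation for the one-dimensional Wick-ordered quintic Schrödinger equation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We derive the six-wave kinetic equation from the Wick-ordered quintic Schrödinger equation on a large circle with Gaussian data. The derivation holds at the kinetic time scale, on every compact subinterval of the lifespan of the kinetic solution, and includes propagation of chaos. It covers both signs of the nonlinearity and all box sizes from the kinetic time to a stretched exponential of it. To our knowledge, it is the first derivation of a wave kinetic equation at the kinetic time in dimension one, and the first for six-wave interactions. Long times are reached by analytic continuation in the coupling constant.

## 1. Introduction

### 1.1 The result

Let $\mathbb Z_L=L^{-1}\mathbb Z$, and write functions on $\mathbb R/2\pi L\mathbb Z$ as $u=L^{-1/2}\sum_{k\in\mathbb Z_L}u_ke^{ikx}$. Fix $0\le n_0\in C_c^\infty(\mathbb R)$ and independent standard complex Gaussians $g_k$. Put $\mathfrak m=L^{-1}\sum_kn_0(k)$ and consider
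$$
i\partial_tu+\partial_x^2u=\varepsilon\big(|u|^4-6\mathfrak m|u|^2+6\mathfrak m^2\big)u,\qquad u_k(0)=\sqrt{n_0(k)}\,g_k. \tag{1}
$$
The nonlinearity is $|u|^4u$, Wick-ordered with respect to $\mathfrak m=\mathbb E|u(0,x)|^2$. Thus (1) is a deterministic Hamiltonian cubic–quintic equation, and only the data are random.

Wave turbulence theory predicts that $\mathbb E|u_k(t)|^2\approx n(\varepsilon^2t,k)$, where $n(0)=n_0$ and
$$
\partial_\tau n=24\pi\int n\,n_1\cdots n_5\Big(\frac1n-\frac1{n_1}+\frac1{n_2}-\frac1{n_3}+\frac1{n_4}-\frac1{n_5}\Big)\delta(\Omega)\,dk_1\cdots dk_4. \tag{2}
$$
Here $n_i=n(\tau,k_i)$ and
$$k=k_1-k_2+k_3-k_4+k_5,\qquad \Omega=k^2-k_1^2+k_2^2-k_3^2+k_4^2-k_5^2 .$$
Section 2 shows that (2) is locally well posed for continuous functions with $\sup\langle k\rangle^2|n|<\infty$. Let $\tau_{\max}\in(0,\infty]$ be the lifespan in this space.

**Theorem 1.** There is an absolute constant $c_0>0$ with the following property. Let $0<\tau_*<\tau_{\max}$, let $\varepsilon\in\mathbb R\setminus\{0\}$ be sufficiently small, and let
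$$\varepsilon^{-2}\le L\le\exp(|\varepsilon|^{-c_0}).$$
On an event $\mathcal E$ of probability at least $1-\exp(-|\varepsilon|^{-c_0})$, the $H^1$ solution of (1) exists on $[0,\tau_*\varepsilon^{-2}]$, and
$$
\sup_{0\le t\le\tau_*\varepsilon^{-2}}\ \sup_{k\in\mathbb Z_L}\Big|\mathbb E\big[1_{\mathcal E}|u_k(t)|^2\big]-n(\varepsilon^2t,k)\Big|\le C|\varepsilon|^{1/12}.
$$
More generally, for fixed integers $p_i,q_i\ge0$, uniformly in such $t$ and in distinct $k_1,\dots,k_d$,
$$
\mathbb E\Big[1_{\mathcal E}\prod_{i=1}^du_{k_i}(t)^{p_i}\,\overline{u_{k_i}(t)}^{\,q_i}\Big]=\prod_{i=1}^d1_{p_i=q_i}\,p_i!\,n(\varepsilon^2t,k_i)^{p_i}+O(|\varepsilon|^{1/12}). \tag{3}
$$
If $\varepsilon>0$, the factor $1_{\mathcal E}$ can be removed. The constants and the threshold for $\varepsilon$ depend only on $n_0$, $\tau_*$ and the order of the moment.

### 1.2 Previous results

De Suzzoni [1] raised the problem of deriving (2) from a quintic equation in dimension one. She used a truncated nonlinearity built from Wick products of Kondratiev distributions, and projected the solution onto finitely many Wiener chaoses. For a special $\varepsilon$, exponentially small in $L$, she obtained a collision term evaluated on the initial spectrum, with a coefficient that is discontinuous in time. Banks, Buckmaster, Korotkevich, Kovačič and Shatah [2] tested (2) numerically. Zahedi [3] derived a non-kinetic limit for a quintic system in dimension $d\ge2$.

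For the cubic equation in dimension $d\ge3$, following [4, 5, 6], Deng and Hani reached the kinetic time [7, 8], proved propagation of chaos [9], and covered the lifespan of the kinetic solution [10].

In dimension one, the known results stop a power short of the kinetic time $T_{\rm kin}$. Up to arbitrarily small power losses, Vassilev [11] reached $T_{\rm kin}^{5/8}$ for the MMT model. Vassilev and Wu [12], building on [13, 14], reached $T_{\rm kin}^{2/3}$ for the $\beta$-FPUT chain. On those time scales the spectrum changes by $o(1)$. Theorem 1 describes changes of order one, for the exact solution and with the full nonlinear collision operator.

Theorem 1 does not cover $L<\varepsilon^{-2}$ or the pure power $|u|^4u$. The pure power equals ${:}|u|^4u{:}+6\mathfrak m\,{:}|u|^2u{:}+6\mathfrak m^2u$, so it also contains a four-wave interaction of the same strength. Controlling such an interaction up to time $\varepsilon^{-2}$ in dimension one remains open.

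### 1.3 Method

We replace $\varepsilon$ by $z\varepsilon$ with $z$ complex, and expand correlations in skeleton graphs. In physical space, the dispersive estimate shows that these graphs are exactly marginal at time $\varepsilon^{-2}$. Local oscillation and one cancellation then give a power gain per vertex outside ladders, which beats the factorial number of graphs.

The resulting approximate correlations are bounded and holomorphic for $z$ near $[0,1]$. Re-expanding the Picard series in a conformal variable gives a very accurate approximate solution on the whole time interval, without iterating in time.

Several ingredients are classical: response and correlation diagrams [15], skeleton expansions [16], power counting by sectors [17], and summation of series by conformal maps. The cancellation is a simple relative of the irregular chain cancellation in [7]. The use of an approximate inverse for the linearized equation also follows [7, 10]. All the versions needed here are proved below.

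**Notation.** Put $T=\varepsilon^{-2}$ and $I=[0,\tau_*T]$. Constants never depend on $T$, $L$, the momenta or the graph. Spatial integrals use Lebesgue measure divided by $2\pi$. Fix a smooth partition of unity $\psi_j(k)=\psi(k-j)$, $j\in\mathbb Z$, with $\psi\ge0$ supported in $[-1,1]$. A *block function* is a function supported in an interval of length 4.

## 2. The kinetic equation with complex couplings

Let $X^d$ be the space of $C^d$ functions such that $\langle k\rangle^2\partial^if$ is bounded for $i\le d$. Define
$$Q_s(f_1,\dots,f_5)(k)=\int e^{is\Omega}\prod_{i=1}^5f_i(k_i)\,dk_1\cdots dk_4,\qquad Q^\pm=\int_0^\infty Q_{\pm s}\,ds .$$
Let $Q_s^L$ be the same expression with the integral replaced by $L^{-4}\sum_{k_1,\dots,k_4\in\mathbb Z_L}$.

In the variables $k_1-k,\dots,k_4-k$, the phase $\Omega$ is a nondegenerate quadratic form independent of $k$. Hence $\partial_k$ acts on $Q_s$ by the Leibniz rule. For block functions, stationary phase gives $|Q_s|\lesssim\langle s\rangle^{-2}\prod\|f_i\|_{C^5}$, uniformly in the positions of the blocks.

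The operator $Q^++Q^-$ is integration against the positive measure $2\pi\delta(\Omega)$. On block functions it is therefore bounded by $C\prod\|f_i\|_\infty$. Sum over blocks, using $\langle\cdot\rangle^{-2}*\langle\cdot\rangle^{-2}\lesssim\langle\cdot\rangle^{-2}$. We find that $Q^++Q^-$ is bounded on $X^d$. If one argument is only in $C_b^d$, its value is in $C_b^d$. The same statements hold for $Q^\pm$ with a loss of five derivatives.

Set
$$\mathcal G[f,g]=12(Q^++Q^-)(f,g,f,g,f),\qquad \gamma^\pm[f]=-36Q^\pm(1,f,f,f,f)+24Q^\pm(f,1,f,f,f).$$
Then (2) reads $\partial_\tau n=\mathcal G[n,n]+(\gamma^+[n]+\gamma^-[n])n$. This is a polynomial ODE in every $X^d$. The equation for each derivative of positive order is linear in that derivative, so the lifespan in every $X^d$ is $\tau_{\max}$.

**Lemma 2.** There is a bounded convex open set $D\supset[0,1]$ in $\mathbb C$, invariant under conjugation, such that the system
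$$
\partial_\tau n_{zz'}=zz'\mathcal G[n_{zz'},n_{z'z}]+\big(z^2\gamma^+[n_{zz}]+z'^2\gamma^-[n_{z'z'}]\big)n_{zz'},\qquad n_{zz'}(0)=n_0, \tag{4}
$$
has a solution holomorphic in $(z,z')\in D^2$ and bounded in $C^1([0,\tau_*];X^{10})$. Moreover $n_{11}=n$, and $\gamma^\pm[n_{zz}]$ is bounded in $C_b^{10}$.

*Proof.* For $z=z'\in[0,1]$ the solution is $n_{zz}(\tau)=n(z^2\tau)$. By holomorphic dependence of ODEs on parameters, $n_{zz}$ exists in $X^{15}$ for $z$ near $[0,1]$.

Now take $z,z'\in[0,1]$, and put $E_z(\tau,\tau')=\exp\int_{\tau'}^\tau z^2\gamma^+[n_{zz}]$. We seek $n_{zz'}=f$ and $n_{z'z}=\bar f$, where
$$f(\tau)=(E_z\overline{E_{z'}})(\tau,0)\,n_0+zz'\int_0^\tau(E_z\overline{E_{z'}})(\tau,\tau')\,\mathcal G[f,\bar f](\tau')\,d\tau' .$$
For $z=z'$, local Picard iteration of this equation shows that $n_{zz}\ge0$. For general $z,z'$, Cauchy–Schwarz shows that the right side preserves the set $\{|f|\le\sqrt{n_{zz}n_{z'z'}}\}$. This set is bounded in $X^0$, so Picard iteration converges on all of $[0,\tau_*]$. Regularity propagates as before.

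Thus the ODE for $(n_{zz'},n_{z'z})$ is solvable in $X^{10}$ for parameters in $[0,1]^2$, and hence in a complex neighbourhood of that square. Take for $D$ a thin neighbourhood of $[0,1]$. ∎

For $t,s\in I$, define the *kinetic propagators*
$$\mathring r_z^\pm(t,s)=1_{t\ge s}\exp\int_{s/T}^{t/T}z^2\gamma^\pm[n_{zz}]\,d\tau,$$
$$\mathring c_{zz'}(t,s)=\mathring r_z^+(t,t\wedge s)\;n_{zz'}\big(\tfrac{t\wedge s}T\big)\;\mathring r_{z'}^-(s,t\wedge s). \tag{5}$$
They are bounded and $C/T$-Lipschitz in the times, with values in $C_b^{10}$ and $X^{10}$ respectively. For $\mathring r$ this holds on $t\ge s$.

## 3. The skeleton expansion

Let $P(y)=y^2-6\mathfrak my+6\mathfrak m^2$. For $\sigma=\pm$, consider
$$i\sigma\partial_tu^\sigma+\partial_x^2u^\sigma=z\varepsilon P(u^+u^-)u^\sigma,\qquad u^\sigma=L^{-1/2}\sum_ka_k^\sigma(t)e^{i\sigma(kx-k^2t)},$$
with data $(u(0),\overline{u(0)})$. Write this system as $\partial_ta=z\mathcal F_t(a)$. At $z=1$ it is (1).

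In this section $a(t;z)$ is the formal power series solution, and $G^{\sigma\sigma'}_{kk'}(t,s;z)$, $s\le t$, is the propagator of the equation linearized at $a$. Their coefficients involve only finite momentum sums. The mass $\sum_ka_k^+a_k^-$ is conserved as a formal series.

A *factor* is one of the series $a_k^\sigma(t;z)$ or $G_{kk'}^{\sigma\sigma'}(t,s;z)$. We study $\mathbb E\prod_{\alpha=1}^dX_\alpha(z_\alpha)$ for a fixed number of factors, each with its own coupling. We call $\alpha$ a *colour*. The *full propagators* are
$$r_z^\sigma(t,s,k)=1_{t\ge s}\,\mathbb E\,G_{kk}^{\sigma\sigma}(t,s;z),\qquad c_{zz'}(t,s,k)=\mathbb E\,a_k^+(t;z)a_k^-(s;z').$$
Their constant terms, $1_{t\ge s}$ and $n_0$, are the *bare propagators*.

### 3.1 Graphs

A *vertex* $v$ has a time $t_v\in I$, a colour $\alpha$, and six numbered half-edges $h$. Three have sign $\sigma_h=+$ and three have sign $-$. One half-edge is marked as the *output*, and the others are *inputs*. The vertex contributes
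$$\tfrac i3\,\sigma_{\rm out}\,z_\alpha\,\varepsilon\,L^{-2}\;1_{\sum_h\sigma_hk_h=0}\;e^{-it_v\sum_h\sigma_hk_h^2}. \tag{6}$$

A *terminal* is a single half-edge with fixed time, momentum and colour. Each factor has an input terminal of sign $\sigma$ at $(t,k)$. A factor $G$ also has an output terminal of sign $-\sigma'$ at $(s,k')$.

An edge joins a $+$ half-edge to a $-$ half-edge and carries one momentum $k\in\mathbb Z_L$. There are two kinds.

* A *C-edge* joins two inputs. It contributes $c_{zz'}(t,s,k)$, where $(z,t)$ belongs to the $+$ end and $(z',s)$ to the $-$ end.
* An *R-edge* joins an output at time $s$ to an input of the same colour, of sign $\sigma$, at time $t$. It contributes $r_z^\sigma(t,s,k)$.

A graph with a directed cycle of R-edges contributes zero. We call the other graphs *acyclic*. A *loop* is an edge from a vertex to itself.

By Picard iteration and Wick's theorem, $\mathbb E\prod X_\alpha$ is a sum over loopless graphs with bare propagators. Vertices are labelled, momenta are summed, times are integrated, and a graph $\Gamma$ with $|\Gamma|$ vertices has weight $1/|\Gamma|!$. Indeed, the R-edges form the Duhamel trees and the C-edges pair their leaves. The factor $1/3$ in (6) compensates for the choice of output. Each loop between two leaves equals $\mathfrak m$ and cancels the corresponding Wick counterterm.

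For a set $S$ of vertices, let $e(S)$ be the number of its half-edges that are not joined inside $S$. Half of them have each sign, so $e(S)$ is even. An unjoined half-edge is a *leg*.

A *skeleton* is a connected loopless graph without terminals, with $p\ge2$ numbered legs, such that
$$e(S)\ge4\quad\text{for every nonempty proper subset }S\text{ of the vertices.} \tag{7}$$
A *melon* is a skeleton with two vertices and two legs.

Let $\mathcal A_\Gamma(\mathbf t,\mathbf k)$ be $L^{p/2-1}$ times the product of the vertex and edge contributions, summed over edge momenta. Here $\mathbf k$ lists the momenta of the legs. If leg $i$ is at the vertex $v(i)$, put
$$\mathcal A_\Gamma[h](\mathbf k)=\frac1{|\Gamma|!}\int_{I^{|\Gamma|}}\mathcal A_\Gamma(\mathbf t,\mathbf k)\prod_{i=1}^ph_i(t_{v(i)},k_i)\,d\mathbf t .$$
For $p=2$ this is a function of one momentum.

Let $\Sigma_z^\sigma[h_1,h_2]$ be the sum of $\mathcal A_\Gamma[h]$ over two-leg skeletons with coupling $z$ whose first leg is an output of sign $-\sigma$ and whose second leg is an input. Let $F_{zz'}[h_1,h_2]$ be the sum over those with two output legs, of signs $-,+$ and couplings $z,z'$.

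**Lemma 3.** With full propagators on all edges, the following identities of formal series hold.

(i) $\mathbb E\prod X_\alpha$ is a sum of products, indexed by partitions of the terminals into sets of even size. A pair contributes the propagator between its terminals, or zero if no edge can join them. A set of $p\ge4$ terminals contributes $L^{1-p/2}\sum_\Gamma\mathcal A_\Gamma[h]$. This sum is over skeletons with $p$ legs, and $h_i$ is the propagator between leg $i$ and terminal $i$.

(ii) The Dyson equations hold:
$$
\begin{aligned}
r_z^\sigma(t,s)&=1+\Sigma_z^\sigma\big[1_{[0,t]},\,r_z^\sigma(\cdot,s)\big]\qquad(s\le t),\\
c_{zz'}(t,s)&=r_z^+(t,0)\,n_0\,r_{z'}^-(s,0)+F_{zz'}\big[r_z^+(t,\cdot),\,r_{z'}^-(s,\cdot)\big].
\end{aligned} \tag{8}
$$

*Proof.* (i) Every component of a contributing graph contains a terminal, so $e(S)\ge2$ for nonempty $S$. Call $S$ an *insertion* if $e(S)=2$. We have $e(S\cup S')+e(S\cap S')\le e(S)+e(S')$. Hence the union of two intersecting insertions is an insertion, and so is the union of two adjacent ones. Maximal insertions are therefore disjoint and nonadjacent. Replace each, together with its two outgoing edges, by a single edge. The result has no insertion.

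Conversely, place connected two-leg graphs on some edges of a graph without insertions. A set containing an old vertex has $e\ge4$, since at least four old edges give edge-disjoint paths out of it. So the maximal insertions are exactly the graphs we placed. This is a bijection, and the weights $1/|\Gamma|!$ factor when the labels are distributed.

The sum of everything that can be placed on an edge is the full propagator. Insertions between two outputs, or between an input and an output of different colours, vanish by following the R-edges.

A loop of the reduced graph must carry a nonempty insertion. If the loop uses the output, there is a cycle of R-edges. Otherwise its momentum is free, and it gives the factor
$$L^{-1}\sum_k\big(c_{zz}(t,t,k)-n_0(k)\big)=0,$$
by conservation of mass. This proves (i).

(ii) In a connected two-leg graph, every bridge separates the legs, by parity. So the graph is a chain of bridgeless two-leg pieces. In each piece, reduce the insertions that avoid the vertices carrying legs, and discard loops as above.

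The results are exactly the two-leg skeletons. Indeed, a set containing exactly one leg is left by an odd number of edges, and that number is not 1. A proper set containing both legs has a complement with $e\ge4$. Conversely, (7) excludes bridges.

A piece with two input legs vanishes. A chain for $r$ thus consists of $\Sigma$ pieces. A chain for $c$ has exactly one bare C-edge or $F$ piece, with chains of $\Sigma$ pieces on both sides. This is (8). ∎

Counting pairings, the melon parts of $\Sigma_z^\pm$ and $F_{zz'}$ are $T^{-1}\iint h_1(t_1)h_2(t_2)(\cdots)\,dt_1dt_2$, with the respective kernels
$$
\begin{gathered}
z^2\big[-36\,Q^L_{\pm(t_1-t_2)}(r^\pm,c^\mp,c^\pm,c^\mp,c^\pm)+24\,Q^L_{\pm(t_1-t_2)}(c^\pm,r^\mp,c^\pm,c^\mp,c^\pm)\big],\\
12zz'\,Q^L_{t_1-t_2}(c^+,c^-,c^+,c^-,c^+).
\end{gathered} \tag{9}
$$
Here $r^\pm=r_z^\pm(t_1,t_2)$, $c^+=c_{zz'}(t_1,t_2)$ and $c^-=c_{z'z}(t_2,t_1)$, with $z'=z$ in the first line. The numbers $36=3\cdot3\cdot4$ and $24=2\cdot2\cdot6$ count the slot receiving the R-edge, the input leg, and the remaining pairings. Also $12=3!\,2!$.

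## 4. Kernel estimates

We reduce every $L\ge T$ to a circle of size $T$. Put $\ell=L/\lfloor L/T\rfloor\in[T,2T)$ and $\mathbb T=\mathbb R/2\pi\ell\mathbb Z$. For a coset $\Xi$ of $\ell^{-1}\mathbb Z$ in $\mathbb Z_L$ and a block function $g$, set
$$\check g_\Xi(x)=\ell^{-1}\sum_{k\in\Xi}g(k)e^{ikx},\qquad\|g\|_A=\max_\Xi\|\check g_\Xi\|_{L^1(\mathbb T)}.$$
The function $\check g_\Xi$ is periodic up to a constant phase, and $g(k)=\int_{\mathbb T}\check g_\Xi e^{-ikx}dx$ on $\Xi$.

The norm is submultiplicative. It is invariant under reflection, translation by $\mathbb Z_L$, and multiplication by $e^{iky}$. Plancherel and Poisson summation give
$$\|g\|_\infty\le\|g\|_A\lesssim\min\big(T^{1/2}\|g\|_\infty,\ \|g\|_{C^2}\big). \tag{10}$$
For general $g$, put $\|g\|_{A_q}=\sup_j\langle j\rangle^q\|\psi_jg\|_A$. Then $A_0\cdot A_q\subset A_q$.

A skeleton has $b=2|\Gamma|+1-p/2$ independent cycles, and its momentum sum is normalized by $L^{-b}$. Split this sum according to the cosets of the edge momenta. There are $(L/\ell)^b$ admissible choices. So, apart from the vertex constants $\frac i3\sigma_{\rm out}z_\alpha\varepsilon$, the amplitude $\mathcal A_\Gamma$ is an average of integrals
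$$\ell^{-1}\int_{\mathbb T^{|\Gamma|}}\prod_eK_e(x_{e^+}-x_{e^-})\prod_{i=1}^pe^{i\sigma_i(k_ix_{v(i)}-k_i^2t_{v(i)})}\,d\mathbf x . \tag{11}$$
Here $e^\pm$ are the ends of $e$, $g_e$ is its propagator, $\theta_e=t_{e^+}-t_{e^-}$, and $K_e=(e^{-i\theta_ek^2}g_e)^\vee_{\Xi_e}$. The integrand is periodic in each variable. All our estimates are uniform in the cosets, which we now fix.

For $\lambda\ge1$, let $\omega_\lambda(x)=\sum_{\nu\in\mathbb Z}\langle(x+2\pi\ell\nu)/\lambda\rangle^{-2}$. Then $\|\omega_\lambda\|_1\sim\lambda$, $\|\omega_\lambda\|_\infty\lesssim1+\lambda/T$ and $\omega_T\sim1$. Below, $\mu$ denotes some probability measure on $\mathbb T$.

**Lemma 4.**

(a) If $g$ is a block function, $K=(e^{-i\theta k^2}g)_\Xi^\vee$ and $\lambda=\langle\theta\rangle$, then
$$|K|\lesssim\|g\|_A\,\lambda^{-1/2}\,\omega_\lambda*\mu . \tag{12}$$

(b) Suppose $|f|\le\lambda^{-1}\omega_\lambda*\mu$, and put $\hat f(k)=\int_0^{2\pi\ell}fe^{-ikx}dx$. Then
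$$\|(\psi_je^{i\theta k^2}\hat f)_\Xi^\vee\|_1\lesssim(1+|\theta|/\lambda)^{1/2}.$$

(c) For $|s|\le\tau_*T$ and $1\le S\le\tau_*T$,
$$\|Q_s^L(f_1,\dots,f_5)\|_{A_2}\lesssim\langle s\rangle^{-3/2}\prod\|f_i\|_{A_2}, \tag{13}$$
$$\int_{-S}^S\|(Q_s^L-Q_s)(f_1,\dots,f_5)\|_{A_2}\,ds\lesssim\frac{S^{11}}L\prod\|f_i\|_{X^{10}}. \tag{14}$$
If one argument is only in $A_0$, respectively $C_b^{10}$, the same bounds hold in $A_0$.

*Proof.* (a) Let $\chi$ be a translate of a fixed smooth cutoff, equal to 1 on the support of $g$. On the line, the kernel of $\chi e^{-i\theta k^2}$ is bounded by a translate of $C\lambda^{-1/2}\langle x/\lambda\rangle^{-2}$, by stationary and nonstationary phase. Periodize this bound and convolve with $|\check g_\Xi|$.

(b) Extend $f$ so that $fe^{-ikx}$ is periodic for $k\in\Xi$. Writing
$$f=\int f\,\frac{\omega_\lambda(\cdot-y)}{\omega_\lambda*\mu}\,d\mu(y)$$
and translating, we may assume $\mu=\delta_0$. The function $f_0=f\langle x/\lambda\rangle^{-2}/\omega_\lambda$ on $\mathbb R$ satisfies $\hat f_0=\hat f$ on $\Xi$, and $|f_0|\le\lambda^{-1}\langle x/\lambda\rangle^{-2}$.

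Thus $g=\psi_je^{i\theta(k-j)^2}\hat f_0$ has $\|g\|_2\lesssim\lambda^{-1/2}$ and $\|g'\|_2\lesssim(\lambda+|\theta|)\lambda^{-1/2}$. Use $\|\check g\|_{L^1(\mathbb R)}^2\lesssim\|g\|_2\|g'\|_2$ and periodize.

(c) By summing over blocks, we may assume the $f_i$ are block functions. Then $Q_s^L$ is an average of functions $e^{isk^2}\hat f$, where $f$ is a product of five kernels. So (a) and (b) give (13).

For (14), Taylor expand $\Omega$ at a point of the support. It is an affine function, with slopes $b_i$ in $k_1,\dots,k_4$, plus a quadratic with bounded derivatives on the support. Apply Poisson summation. By (10), the term of index $\nu\in\mathbb Z^4$ has $A$-norm at most
$$CS^{10}\prod_{i=1}^4\langle sb_i+2\pi L\nu_i\rangle^{-2}\prod\|f_i\|_{C^{10}}.$$
Finally, $\int_{-S}^S\sum_{\nu\in\mathbb Z\setminus0}\langle sb+2\pi L\nu\rangle^{-2}ds\lesssim S/L$ for every real $b$. This is immediate if $|b|S\le\pi L$, and follows by periodicity otherwise. ∎

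## 5. The skeleton estimate

We now allow arbitrary numerical propagators, with couplings in $D$ and with $r(t,s)=0$ for $t<s$. Define
$$\|(r,c)\|=\sup\|r_z^\pm(t,s)\|_{A_0}+\sup\|c_{zz'}(t,s)\|_{A_2}.$$

**Proposition 5.** There is an absolute $\kappa>0$ with the following property. Suppose $\|(r,c)-(\mathring r,\mathring c)\|\le T^{-1/30}$ and $\sup_t\|h_i(t)\|_{A_0}\le1$. Prescribe the signs, colours and input or output types of $p$ legs. Let $\mathcal S$ be the sum of $\mathcal A_\Gamma[h]$ over skeletons with these legs that are not melons and satisfy $|\Gamma|\le T^\kappa$. Then, for large $T$,
$$\sup_{\mathbf k}|\mathcal S(\mathbf k)|\le T^{p/4-1}(\log T)^C .$$
For $p=2$ the same bound holds in $A_0$. It holds in $A_2$ if both legs are outputs.

The proof occupies the rest of this section. The "size" of a term means its modulus at fixed $\mathbf k$ or, when $p=2$, the norm $\|\psi_j\cdot\|_A$ for a fixed $j$.

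### Step 1. Localization

Insert $1=\sum_{j_e}\psi_{j_e}(k_e)$ on every edge, and regard the integers $j_e$ as part of the graph. Each edge symbol is now a block function. Its $A$-norm is $O(1)$ on R-edges and $O(\langle j_e\rangle^{-2})$ on C-edges. Put $w=\prod_{\text{C-edges}}\langle j_e\rangle^{-2}$.

Assign each leg an integer within distance 1 of its momentum, using $j$ when the size is an $A$-norm. We need only keep choices with $|\sum_h\sigma_hj_h|\le6$ at each vertex. In an acyclic graph the R-edges form trees rooted at the output legs. Given the integers on the C-edges and legs, each R-edge in turn has at most 13 choices. Hence
$$\sum_{(j_e)}w\le C^{|\Gamma|}. \tag{15}$$

If $p=2$ and both legs are outputs, there are two trees. Up to an error $6|\Gamma|$, the integer $j$ is a signed sum of the $j_e$ on the C-edges between them. The largest of these satisfies $\langle j_e\rangle\gtrsim\langle j\rangle/|\Gamma|$, and is determined by the others up to $O(|\Gamma|)$ choices. So (15) then holds with an additional factor $\langle j\rangle^{-2}$.

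In intermediate estimates we suppress the weights $\langle j_e\rangle^{-2}$.

### Step 2. Nodes, bonds and swaps

By (7), and since melons are excluded, two vertices are joined by at most four edges. A *rung* is a pair of vertices joined by exactly four. Rungs are disjoint. By (12), the product $W(x)=\sum_\xi W_\xi e^{i\xi x}$ of the kernels of a rung with time gap $s$ satisfies
$$\|W\|_1\lesssim\langle s\rangle^{-1},\qquad\sum_\xi|W_\xi|\lesssim\|W\|_2\lesssim\langle s\rangle^{-3/2}. \tag{16}$$
The middle inequality holds because the frequencies $\xi$ lie in an interval of bounded length.

A *node* is a rung or a vertex in no rung. A *bond* is the nonempty set of all edges between two nodes. Two kinds of bond will give a gain.

* A bond is *charged* if the signs of its half-edges at one of its nodes have nonzero sum.
* A *fork* is an uncharged bond of two edges $va$, $vb$, where $a=b$ is allowed. One of the edges must use the output of $v$, and $a,b$ must have the same colour.

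A fork is *swappable* if its other edge is a C-edge and the integers on its two edges differ by at most 2. To *swap* it, move the output mark of $v$ to the other edge. This exchanges the R-edge and the C-edge, and reverses the sign of (6) at $v$.

Swaps are commuting involutions. They preserve legs, colours, signs, nodes, bonds and the set of forks. Each changes $w$ by a bounded factor. We group graphs into classes under swaps. A class with no acyclic member contributes zero, so fix a class with an acyclic member $\Gamma$.

### Step 3. Removing ladders

A rung is *inner* if it has exactly two bonds, each consisting of two disjoint edges to another rung. It is *deep* if it and its two neighbours are inner. Swaps do not affect edges at inner rungs.

Since $\Gamma$ is connected and has legs, the deep rungs form chains. A maximal chain $(a_i,b_i)_{1\le i\le n}$ lies between two distinct inner rungs $(a_0,b_0)$ and $(a_{n+1},b_{n+1})$. Label it so that the edges are $a_ia_{i+1}$ and $b_ib_{i+1}$. Delete each such chain and insert two edges $a_0a_{n+1}$ and $b_0b_{n+1}$, called *rails*. Let $\Gamma'$ be the result, and put $m=|\Gamma'|$.

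The graph $\Gamma'$ is connected and loopless, and it is not a melon. It also satisfies (7). This is clear for a set that splits a rung. For any other set, attach each deleted chain to the side containing its rung $(a_0,b_0)$, and apply (7) in $\Gamma$.

**Claim.** Integrate over the vertices of a chain of $n$ rungs, including their factors $\varepsilon$. The result is a superposition of products of two rail kernels, of total mass at most $C^n\log T/\lfloor n/2\rfloor!$. Each rail kernel is bounded by $\lambda^{-1/2}(\omega_\lambda*\mu)(x-x')$. Here $\lambda$ is either $T$ or $\langle t-t'\rangle$, where $t,t'$ are the times at the ends of the rail. The choice depends only on the signs in the chain.

To prove this, fix the times and expand each deleted rung in its Fourier series. By (16), this costs $C\langle s_i\rangle^{-3/2}$, where $s_i=t_{a_i}-t_{b_i}$. The two rails decouple.

Integrating the positions forces the momenta along a rail to have the form $\pm k+\text{const}$. Up to a phase, the rail is therefore a kernel as in Lemma 4(a). Its symbol has $A$-norm at most $C^n$, and its parameter $\theta$ is the sum of the $\theta_e$ along the rail.

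The coefficient of $t_{a_i}$ in $\theta$ is $0$ or $\pm2$. The coefficient of $t_{b_i}$ in the parameter $\theta'$ of the other rail is its negative. If all these coefficients vanish, then $|\theta|$ and $|\theta'|$ are the differences of the end times, and we use (12).

Otherwise we take $\lambda=T$ for both rails, at the cost of a factor $C^nT\langle\theta\rangle^{-1/2}\langle\theta'\rangle^{-1/2}$. Choose a rung with nonzero coefficient. At fixed $s_i$, the average of this factor over the time of that rung is at most $C^n\log T$.

Finally, follow the outputs from a vertex of the middle rung. By acyclicity the path leaves the chain. It visits at least $n/2$ rungs, and times increase along it. Parametrize each rung by $s_i$ and the time of one vertex, chosen on the path if possible. After setting aside the rung used above, at least $n/2-1$ of these times are ordered. Since $\varepsilon^2|I|=\tau_*$ and $\langle s\rangle^{-3/2}$ is integrable, the claim follows.

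Every edge of $\Gamma'$ now has a *length* $\lambda_e\lesssim T$ and obeys (12) with $\lambda=\lambda_e$. The times at its ends differ by $O(\lambda_e)$. Put $\Pi=\prod_{\rm chains}C^n/\lfloor n/2\rfloor!$. We will show that the class has size at most
$$\frac{w\,\Pi}{|\Gamma|!}\,(\log T)^{Cm}\,T^{p/4-1}\min\big(1,\,T^{p+1-c_1m}\big), \tag{17}$$
with an absolute $c_1>0$.

### Step 4. Power counting

In this step we treat the at most $2^m$ members of the class separately. Choose a spanning tree $\mathcal T$ of $\Gamma'$. Use $L^1$ bounds on $\mathcal T$ and $L^\infty$ bounds on the other edges. This bounds (11) by
$$C^m\prod_e\lambda_e^{-1/2}\prod_{e\in\mathcal T}\lambda_e . \tag{18}$$

For $p=2$, (18) also bounds the $A$-norm. If the legs are at the same vertex, (11) is constant on each coset. Otherwise, integrate all variables except the difference of the positions of the two legs. The resulting function is bounded by (18) times $\lambda^{-1}\omega_\lambda*\mu$, where $\lambda$ is the largest length on the tree path between the legs. Their times differ by at most $Cm\lambda$, so Lemma 4(b) applies.

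Split the time integral into sectors $2^{l_e}\le\lambda_e<2^{l_e+1}$, where $0\le l_e\le J$ and $2^J\sim T$. There are at most $(J+1)^{3m}$ sectors. In each, take $\mathcal T$ to be a minimal spanning tree for the $l_e$. The sector has volume at most $C^mT\prod_{\mathcal T}2^{l_e}$.

Let $\mathcal P_i$ be the partition of the vertices into components of the graph with edges $\{l_e<i\}$. Exactly $|\mathcal P_i|-1$ tree edges have $l_e\ge i$. At least $\frac12(\sum_{S\in\mathcal P_i}e(S)-p)$ edges have $l_e\ge i$. Including the factor $|\varepsilon|^m\le C^m2^{-Jm/2}$, the sector contributes at most
$$C^m\,T^{p/4-1}\prod_{i=1}^J\prod_{S\in\mathcal P_i}2^{-d(S)},\qquad d(S)=\frac{|S|}2+\frac{e(S)}4-2 . \tag{19}$$

Nodes have $d(S)=0$. Other pairs have $d(S)\ge1/2$. Larger sets have $e(S)\ge2$, so $d(S)\ge0$. This proves (17) with the minimum replaced by 1. That suffices for $m\le4$, so assume $m\ge5$ from now on.

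By (7), we then have $d(S)\ge|S|/6$ whenever $S$ is not a node. For a small $\eta>0$, call an edge *short* if $\lambda_e\le T^{1-\eta}$. Suppose at least $\eta m$ edges outside rungs are short. For every $i$ with $2^i>T^{1-\eta}$, at least $\eta m/3$ vertices lie in components that are not nodes. Thus, on this part of the time domain,
$$\text{(19) is at most }C^m\,T^{p/4-1}\,T^{-\eta^2m/18}. \tag{20}$$

### Step 5. There are many good bonds

Call a bond *good* if neither of its nodes is an inner rung, and it is charged or a fork. Good bonds are bonds of both $\Gamma$ and $\Gamma'$. Their nodes meet no rail.

**Lemma 6.** Every node of $\Gamma'$ is within distance 10 of a node that carries a leg or a good bond.

*Proof.* Suppose this fails at a node $V$, and consider the nodes near $V$. By (7), a bond has at most three edges. A bond at an inner rung consists of two disjoint edges. Any other bond is uncharged, so it too has two edges.

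Thus each rung has two bonds. Call the rung *transverse* if each bond meets both of its vertices. Otherwise each bond is attached at a single vertex of the rung.

There cannot be five consecutive transverse rungs in $\Gamma'$, since the middle one would be deep in $\Gamma$. So some node $V_0$ within distance 2 of $V$ is not a transverse rung. By acyclicity, the output of some $v\in V_0$ leaves $V_0$. Its bond has the form $va,vb$, where $va$ uses the output. This bond touches no inner rung, so it is not a fork. Hence $a$ and $b$ have different colours, and they form a transverse rung.

R-edges preserve colour, so the outputs of $a$ and $b$ are not inside that rung. They do not lead to $v$ either: $va$ arrives at an input of $a$, and $b$ does not have the colour of $v$. So both outputs lie in the other bond.

The next node therefore has two vertices of different colours. It is again a transverse rung, and again both its outputs point forward. This continues, also through deleted chains, and produces five consecutive transverse rungs of $\Gamma'$. This is a contradiction. ∎

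Nodes have degree at most 6. We can therefore select at least $c_2m-p$ good bonds, with $c_2>0$ absolute, such that nodes of different selected bonds are distinct and nonadjacent. The same selection serves the whole class.

### Step 6. Each good bond gives a gain

**Lemma 7.** Let $U$ be the union of the two nodes of a good bond. Let $\mathcal K_U$ be the product of the vertex constants and edge kernels inside $U$, summed over the swap if the bond is swappable. For all functions $f_v$ on $I\times[0,2\pi\ell)$ with $|f_v|\le1$,
$$\Big|\int\mathcal K_U\prod_{v\in U}f_v(t_v,x_v)\,dt_v\,dx_v\Big|\lesssim T^{e(U)/4-1/40}.$$

*Proof.* Extend the $f_v$ in space so that the integrand is periodic. Once the times and the displacements inside the rungs are fixed, the bond is a convolution kernel $B$ between the two nodes. We write $\hat B(\xi)$ for its multiplier. It always satisfies $|\hat B|\lesssim1$.

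**Charged bonds.** Suppose there are $q\le3$ edges, with signs $\sigma_i$ at the first node. Their time parameters are $\theta_i=\sigma_i(\theta+s_i)$. Here $\theta$ is the time difference between one chosen vertex of each node, and the $s_i$ depend only on the gaps of the rungs. We claim that
$$\sup_\xi|\hat B(\xi)|\lesssim\langle\Delta\rangle^{-1/2},\qquad\Delta=\sum_i\prod_{i'\ne i}\theta_{i'} .$$

For $q=1$ this is trivial. In general, write each symbol as a superposition of functions $\chi(k)e^{-iky}$, with $\chi$ a smooth cutoff. Then $\hat B(\xi)$ is a normalized sum in $q-1$ variables, with smooth amplitude and a quadratic phase of determinant $\pm\Delta$.

Apply Poisson summation. Each resulting integral is $O(\langle\Delta\rangle^{-1/2})$. The gradient of the phase varies by $O(T)$ on the support, and $\ell\ge T$. So all but $O(1)$ of the integrals are nonstationary, and these sum to $O(T^{-3})$. Since $|\Delta|\lesssim T^2$, the claim follows.

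As a polynomial in $\theta$, $\Delta$ has degree $q-1$ and leading coefficient $\pm\sum\sigma_i\ne0$. Hence
$$\int_{|\theta|\le CT}\langle\Delta\rangle^{-1/2}d\theta\lesssim T^{(3-q)/2}\log T .$$
The integral over the positions of the two nodes is at most $\ell\sup|\hat B|$. The remaining time gives a factor $CT$, and each rung gives $C\log T$ by (16). The total is
$$O\big(T^{-|U|/2+2+(3-q)/2}\log^3T\big)=O\big(T^{e(U)/4-1/2}\log^3T\big),$$
because $e(U)=16-2|U|-2q$.

**Forks.** Let the edges be $va$ and $vb$. If $v$ lies in a rung, first integrate its partner. This gives a factor $O(T^{-1/2}\log T)$, which matches the decrease of $e(U)$ by 2. So assume $U=\{v,a,b\}$. Then $e(U)=8$ if $a=b$, and $e(U)=6$ otherwise. Put $s=t_a-t_b$.

Suppose first that $|s|>T^{1/10}$, so that $\{a,b\}$ is a rung. Expand it in its Fourier series. The two edges of the fork act boundedly on $L^2$, so (16) bounds the spatial integral by $C\ell\langle s\rangle^{-3/2}$. Integrating the times gives $O(|\varepsilon|^3T^{3-1/20})=O(T^{3/2-1/20})$.

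Now let $|s|\le T^{1/10}$, and fix $t_a$, $t_b$ and $x_a-x_b$. We claim that
$$\sup_\xi\int_I|\hat B(\xi)|^2\,dt_v\lesssim T^{1-1/15}. \tag{21}$$
Given (21), Plancherel and Cauchy–Schwarz bound the integral over $(x_a,t_v,x_v)$ by $CT^{2-1/30}$. The remaining integrations and the vertex constants give $O(1)$ if $a=b$, and $O(T^{-1/2}\log T)$ otherwise. So (21) implies the lemma.

To prove (21), note that $B=0$ for $t_v>\max(t_a,t_b)$. The times between $t_a$ and $t_b$ contribute $O(T^{1/10})$. So let $t_v<\min(t_a,t_b)$. If the second edge is an R-edge into $v$, then $B=0$. Otherwise replace both propagators by their kinetic values. This changes $\hat B$ by $O(T^{-1/30})$, which is acceptable.

Let $(t_1,k)$ and $(t_2,k')$ be the time and momentum at the far ends of sign $+$ and $-$, respectively. Up to a phase,
$$\hat B(\xi)=\ell^{-1}\sum_{k-k'=\xi}\Psi(k,k')\,e^{-i(t_1-t_v)k^2+i(t_2-t_v)k'^2+iyk'},$$
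where $y=\pm(x_a-x_b)$. The amplitude $\Psi$ is supported in a square of side 2, and $\|\Psi\|_{C^2}\lesssim1$.

Let $|\xi|\ge T^{-1/2}$. The quadratic coefficient of the phase in $k'$ is $\pm s$. Expanding about the centre of the support and applying Poisson summation gives
$$|\hat B(\xi)|\lesssim\langle s\rangle^2\,\omega_1(2\xi t_v+y'),$$
where $y'$ is independent of $t_v$. Since also $|\hat B|\lesssim1$, the integral in (21) is $O(\langle s\rangle^2(1+|\xi|^{-1}))=O(T^{7/10})$.

Let $|\xi|<T^{-1/2}$. If the fork is not swappable, then $|k-k'|\ge1$ on the support, so $\hat B(\xi)=0$. If it is swappable, its two versions have opposite vertex constants. By (5), their sum is
$$\Psi=\pm\psi_{j}(k)\psi_{j'}(k')\;\mathring r_z^+(t_1,t_v,k)\,\mathring r_z^-(t_2,t_v,k')\,\big[n_{zz}(t_v/T,k)-n_{zz}(t_v/T,k')\big].$$
This is $O(|\xi|)$, which proves (21). ∎

### Step 7. Conclusion

Call an edge of $\Gamma'$ *outer* if it lies in no rung and in no selected bond. Where at least $\eta m$ outer edges are short, use (20).

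Split the rest of the time domain according to the set of short outer edges. There are at most $2^{3m}$ such sets. Absorb the corresponding indicator functions into the outer edges. If there are $E$ outer edges, the product of their suprema is at most $C^mT^{-E/2+2\eta m}$.

Each outer edge has at most one end in the selected sets $U$, and rails have none. So, with the other vertices fixed, Lemma 7 applies separately to each $U$. Swaps at unselected forks are summed by the triangle inequality.

Integrate the remaining nodes in absolute value. A single vertex gives $C|\varepsilon|T\ell\lesssim T^{3/2}$. A rung gives $CT\log T$, by (16). In both cases the factor is at most $CT^{e(V)/4}\log T$, where $V$ is the node.

The values of $e$ on the selected sets and the remaining nodes add up to $2E+p$. Including the factor $\ell^{-1}$ in (11), we obtain
$$(\log T)^{Cm}\,T^{p/4-1}\,T^{2\eta m-(c_2m-p)/40}.$$
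For $p=2$, passing to the $A$-norm costs $T^{1/2}$ by (10). Take $\eta=c_2/160$. Together with (20), this proves (17).

It remains to sum (17). Up to relabelling vertices, there are at most $(Cm)^{3m+p}$ reduced graphs with marked rails, and $C^n$ chains of length $n$. There are at most $m$ chains, and $\sum_nC^n/\lfloor n/2\rfloor!<\infty$. By (15), the size of $\mathcal S$ is at most
$$T^{p/4-1}\sum_{m\le T^\kappa}(Cm)^{3m+p}(\log T)^{Cm}\min\big(1,T^{p+1-c_1m}\big).$$
For two output legs there is an additional factor $\langle j\rangle^{-2}$.

Take $\kappa=c_1/6$. The terms with $m\ge4(p+1)/c_1$ sum to $O(1)$. The finitely many others sum to $O((\log T)^C)$. This proves Proposition 5. ∎

## 6. Solving the Dyson equations

**Proposition 8.** Truncate (8) to skeletons with $|\Gamma|\le T^\kappa$. For large $T$, the truncated system has a solution $(r,c)$, holomorphic for couplings in $D$, with
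$$\|(r,c)-(\mathring r,\mathring c)\|\lesssim T^{-1/24}.$$
Its Taylor coefficients at zero agree with those of the full propagators up to total degree $T^\kappa$.

*Proof.* Work in the Banach space of families $(r,c)$ of finite norm that are measurable in the times and holomorphic in the couplings. Write the right side of the truncated system as $\Phi_0+\Phi_1$, where $\Phi_1$ collects the skeletons that are not melons.

*The non-melon part.* By Proposition 5, the polynomial map $\Phi_1$ is $O(T^{-1/3})$ on the ball of radius $T^{-1/30}$ about $(\mathring r,\mathring c)$. By Cauchy's estimate on complex lines, its Lipschitz constant on the ball of half that radius is $o(1)$.

*The melon part.* Insert the weight $e^{-\Lambda\max(t,s)/T}$ in both suprema defining the norm. By (9) and (13), variations $\delta r,\delta c$ in the ball change the two components of $\Phi_0$ by at most
$$C\Lambda^{-1}(\|\delta r\|+\|\delta c\|)\qquad\text{and}\qquad C\|\delta r\|+C\Lambda^{-1}\|\delta c\| .$$
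Here we used
$$T^{-1}\int_0^t\!\!\int_0^s\langle t_1-t_2\rangle^{-3/2}e^{\Lambda\max(t_1,t_2)/T}\,dt_2\,dt_1\lesssim\Lambda^{-1}e^{\Lambda\max(t,s)/T}.$$
For a large constant $\Lambda$, the map $\Phi_0$ thus has Lipschitz constant at most $1/2$ in the equivalent weighted norm $\Lambda^{1/2}\|r\|+\|c\|$.

*The defect.* Evaluate $\Phi_0$ at $(\mathring r,\mathring c)$, and put $S=T^{1/12}$. We make three replacements in the melon integrals.

1. Discard $|t_1-t_2|>S$. By (13), the error is $O(S^{-1/2})$.
2. Replace $t_2$ by $t_1$ in all propagators. Let $t_1-t_2$ range over $[0,S]$ and $t_1$ over $[s,t]$ in the equation for $r$. Let them range over $[-S,S]$ and $[0,t\wedge s]$ in the equation for $c$. By (13) and the Lipschitz bounds, the error is $O(S/T)$.
3. Replace $\int_0^SQ^L_{\pm s'}ds'$ by $Q^\pm$. By (14) and the decay of $Q_{s'}$, the error is $O(S^{11}/L+S^{-1})$.

The results are
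$$1+\frac{z^2}T\int_s^t\gamma^\pm[n_{zz}](t_1/T)\,\mathring r_z^\pm(t_1,s)\,dt_1$$
and
$$\mathring r_z^+(t,0)\,n_0\,\mathring r_{z'}^-(s,0)+\frac{zz'}T\int_0^{t\wedge s}\mathring r_z^+(t,t_1)\,\mathring r_{z'}^-(s,t_1)\,\mathcal G[n_{zz'},n_{z'z}](t_1/T)\,dt_1 .$$
By (4) and (5), these equal $\mathring r$ and $\mathring c$. So the defect is $O(T^{-1/24})$, and the contraction principle gives the solution.

The momentum sums converge absolutely and uniformly in the couplings, so we may expand the equations at zero. Every skeleton carries a monomial of degree $|\Gamma|\ge1$ in the couplings. Hence (8) determines the Taylor coefficients recursively, and the omitted skeletons do not affect degrees up to $T^\kappa$. ∎

## 7. Resummation and proof of Theorem 1

### 7.1 Bounds for the resummed series

Fix factors $X_1,\dots,X_d$. In Lemma 3(i), keep the skeletons with $|\Gamma|\le T^\kappa$ and use the propagators of Proposition 8. This defines a holomorphic function $H$ on $D^d$. It has the same Taylor coefficients as $\mathbb E\prod X_\alpha(z_\alpha)$ up to total degree $T^\kappa$.

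By Proposition 5 and $L\ge T$, a set of $p\ge4$ terminals contributes at most $L^{1-p/2}T^{p/4-1}(\log T)^C=O(T^{-1/2})$. Therefore
$$H=\sum_{\text{pairings of the terminals}}\ \prod\text{propagators}+O(T^{-1/2}),\qquad|H|\le C, \tag{22}$$
uniformly in couplings, times and momenta.

Let $\phi$ be the conformal map from the unit disc onto $D$ with $\phi(0)=0$ and $\phi'(0)>0$. By the symmetry of $D$, it has real coefficients, and $\phi(\rho)=1$ for some $\rho\in(0,1)$. For a formal series $X$, write
$$X(\phi(\zeta))=\sum_{n\ge0}X^{[n]}\zeta^n .$$
Thus $a^{[n]}$ is a real linear combination of the Picard terms of order at most $n$. Complex conjugation of $a^{[n]}$ or $G^{[n]}$ reverses the signs $\sigma,\sigma'$.

Put $N=\lfloor T^{\kappa/2}\rfloor$ and $c_0=\kappa/2$. Then $\log L\le T^{\kappa/4}=o(N)$, and $dN\le T^\kappa$ for large $T$. Apply Cauchy's estimate to $H(\phi(\zeta_1),\dots,\phi(\zeta_d))$ on the unit polydisc. We obtain
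$$\mathbb E|a_k^{\sigma,[n]}(t)|^6+\mathbb E|G_{kk'}^{\sigma\sigma',[n]}(t,s)|^4\le C\qquad(n\le N). \tag{23}$$
With $X_N(\zeta)=\sum_{n\le N}X^{[n]}\zeta^n$, the same estimate gives
$$\mathbb E\prod_\alpha X_{\alpha,N}(\rho)=H(1,\dots,1)+O(\rho^N). \tag{24}$$
Since $\mathring c_{11}(t,t)=n(t/T)$, Proposition 8, (22) and (24) show that $a_N(\rho)$ has the moments (3), with error $O(T^{-1/24})=O(|\varepsilon|^{1/12})$.

It remains to compare $a_N(\rho)$ with the exact solution.

### 7.2 An approximate solution and an approximate inverse

Use the norms $\|a\|_{H^s}^2=\sum\langle k\rangle^{2s}|a_k^\sigma|^2$. Uniformly in $L$ and $t$,
$$\|\mathcal F_t(a)\|_{H^1}\lesssim(1+\|a\|_{H^1})^5,\qquad\|\mathcal F_t'(a)\|_{H^s\to H^s}\lesssim(1+\|a\|_{H^1})^4\quad(0\le s\le1).$$
Put
$$\mathbf a(t)=\sum_{n\le N}\|a^{[n]}(t)\|_{H^1},\qquad\mathbf g(t,s)=\sum_{n\le N}\|G^{[n]}(t,s)\|_{H^{1/3}\to L^2}.$$

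Since $n_0$ has compact support, $a^{[n]}$ is supported in $|k|\le CN$. Likewise $G^{[n]}$ is supported on the $O(NL)$ diagonals with $|\sigma k-\sigma'k'|\le CN$. The operator norm of one diagonal is $\sup_{k'}\langle k'\rangle^{-1/3}|G_{kk'}^{[n]}|$. By (23), its fourth moment is at most $C\sum_{k'}\langle k'\rangle^{-4/3}\lesssim L$. Hence
$$Y=\mathbf a(0)+\int_I(1+\mathbf a)^5\,dt+\iint_{s\le t}\mathbf g\,ds\,dt$$
satisfies $\mathbb EY\le L^C$.

Let $M=\rho^{-\beta N}$, where the small absolute constant $\beta>0$ is chosen below, and let $\mathcal E=\{Y\le M\}$. For large $T$, every fixed power of $L$ is less than $M^{1/8}$. Thus
$$\mathbb P(\mathcal E^c)\le M^{-1/2}\le\exp(-|\varepsilon|^{-c_0}).$$

Work on $\mathcal E$. From now on, exponents of $M$ are absolute constants. For $n\le N$, the derivatives $\partial_ta^{[n]}$, $\partial_tG^{[n]}$ and $\partial_sG^{[n]}$ are the $n$th Taylor coefficients of
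$$\phi\,\mathcal F_t(a_N(t)),\qquad\phi\,\mathcal F_t'(a_N(t))\,G_N(t,s),\qquad-\phi\,G_N(t,s)\,\mathcal F_s'(a_N(s)). \tag{25}$$
On the unit disc, $\|a_N\|_{H^1}\le\mathbf a$ and $\|G_N\|_{H^{1/3}\to L^2}\le\mathbf g$. Cauchy's estimate for the first two functions in (25), followed by integration in $t$, gives
$$\sup_t\mathbf a(t)\le M^2,\qquad\sup_t\int_0^t\mathbf g(t,s)\,ds\le M^{10}.$$

Set $\tilde a=a_N(\rho)$ and $\tilde G=G_N(\rho)$. Then $\tilde a(0)$ is the initial datum and $\tilde G(t,t)=\mathrm{Id}$. Since $\phi(\rho)=1$, the errors
$$R_1=\partial_t\tilde a-\mathcal F_t(\tilde a),\qquad R_2=\partial_s\tilde G+\tilde G\,\mathcal F_s'(\tilde a)$$
are, up to sign, the Taylor tails at $\rho$ of the first and third functions in (25). Therefore
$$\|R_1(t)\|_{H^1}+\int_0^t\|R_2(t,s)\|_{H^{1/3}\to L^2}\,ds\le M^C\rho^N. \tag{26}$$

### 7.3 Comparison with the exact solution

Now let $a$ denote the exact local $H^1$ solution at $z=1$, and put $b=a-\tilde a$. Let $\tilde u$ be the wave function corresponding to $\tilde a$. Consider a time interval starting at 0 on which $\|b\|_{L^2}\le1$.

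Conservation of mass and energy, together with the Gagliardo–Nirenberg inequality, gives
$$\|u\|_{H^1}^2\lesssim M^C+|\varepsilon|\,\|u-\tilde u\|_{L^6}^6\lesssim M^C+|\varepsilon|\,\|b\|_{L^2}^4\|b\|_{H^1}^2 .$$
The last term can be absorbed, for either sign of $\varepsilon$. Hence $\|b\|_{H^1}\le M^C$, and the solution can be continued as long as $\|b\|_{L^2}\le1$.

Let $\mathcal N=\mathcal F_t(\tilde a+b)-\mathcal F_t(\tilde a)-\mathcal F_t'(\tilde a)b$. It is at least quadratic in $b$, and $\|u-\tilde u\|_\infty\lesssim\|b\|_{L^2}^{1/2}\|b\|_{H^1}^{1/2}$. Thus
$$\|\mathcal N\|_{L^2}\le M^C\|b\|_{L^2}^{3/2},\qquad\|\mathcal N\|_{H^1}\le M^C\|b\|_{L^2}^{1/2}.$$
By interpolation, $\|\mathcal N\|_{H^{1/3}}\le M^C\|b\|_{L^2}^{7/6}$.

Integrating $\partial_s[\tilde G(t,s)b(s)]$ from $0$ to $t$ yields
$$b(t)=\int_0^t\big[R_2(t,s)b(s)+\tilde G(t,s)(\mathcal N-R_1)(s)\big]\,ds .$$
By (26), the continuous function $Z(t)=\sup_{s\le t}\|b(s)\|_{L^2}$ satisfies $Z(0)=0$ and
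$$Z\le M^{C_1}\big(\rho^N+Z^{7/6}\big),$$
with an absolute $C_1$. Choose $\beta=1/(20C_1)$, so that $M^{C_1}=\rho^{-N/20}$. A continuity argument gives $Z\le2\rho^{19N/20}$. So on $\mathcal E$ the solution exists on all of $I$, and
$$\sup_{t\in I}\|a(t)-\tilde a(t)\|_{L^2}\le2\rho^{19N/20}. \tag{27}$$

By (22) and (24), every fixed moment of $\tilde a_k(t)$ is bounded. Hölder's inequality, (27) and the bound on $\mathbb P(\mathcal E^c)$ therefore transfer (3) from $\tilde a$ to $a$ on $\mathcal E$. Since $u_k=e^{-ik^2t}a_k^+$, and these phases cancel when all $p_i=q_i$, we obtain (3) for $u$.

If $\varepsilon>0$, the conserved mass and energy control the $H^1$ norm, so the solution is global for every datum. Also $|u_k(t)|\le\|u(0)\|_{L^2}$. The contribution of $\mathcal E^c$ to any fixed moment is then at most $L^C\,\mathbb P(\mathcal E^c)^{1/2}\le M^{-1/8}$. This completes the proof of Theorem 1. ∎
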